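\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{mytheorem}{Theorem}
\renewcommand{\themytheorem}{\Alph{mytheorem}}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\N}{\mathcal N}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\sem}{\setminus}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Fatou's theorem for PDE of $p$-Laplace type]{Fatou's theorem for PDE of $p$-Laplace type: failure for every boundary measure, and the exceptional operators}
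\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\nabla\cdot\A(\nabla u)=0$ be an equation of $p$-Laplace type in $\R^n$ with $\A$ odd. We prove that if $p\neq2$, then for every NTA domain and every finite measure $\mu$ on its boundary there is a bounded solution which, at $\mu$-almost every boundary point, has no limit along any curve. The same holds in the complement of a $k$-plane when $p>n-k\ge2$. We then determine, for all $p$, when Fatou's theorem survives. It holds in a half-space exactly when the normal component of $\A$ is linear, and in a bounded Lipschitz domain exactly when $\A$ is linear. Oddness cannot be dropped: there are variational equations with $p\ne2$ for which Fatou's theorem holds in a half-space.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A bounded harmonic function in a half-space has nontangential limits almost everywhere. Wolff discovered in 1984 that this theorem of Fatou is false for the $p$-Laplace equation $\nabla\cdot(|\nabla u|^{p-2}\nabla u)=0$.

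\begin{theorem}[Wolff \cite{W} for $p>2$, Lewis \cite{L} for $1<p<2$]\label{wolff}
Let $p\neq 2$. There are bounded $p$-harmonic functions $\hat u$ and $\hat v>0$ in $\R^2_+$ such that, at almost every point of $\R$, the vertical limit of $\hat u$ does not exist and that of $\hat v$ is $0$.
\end{theorem}

Both functions are gap series built from a periodic solution whose boundary mean differs from its limit at infinity \cite[Lemma 1]{W}. Wolff expected the theorem to extend to other domains. Half-spaces follow by adding dummy variables. Akman, Lewis and Vogel treated the disk \cite{ALV1} and the complement of a $k$-plane \cite{ALV2}. In \cite{ALV2} they also set out to cover general equations of $p$-Laplace type. Their method needs the Martin function to decay more slowly than $|x|^{-k}$, and they verified this only near the $p$-Laplacian and in some explicit examples. On the positive side, the set where limits exist has positive dimension \cite{MW,FGMS}. Related questions on $p$-harmonic measure are studied in \cite{LMW}, and for general averaging operators on trees in \cite{KLW}.

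These counterexamples concern surface measure on very symmetric boundaries. They leave three questions. For which operators does Fatou's theorem fail? In which domains? Can it be saved by replacing surface measure with a measure better adapted to the equation? This paper addresses all three.

\subsection{Definitions and Notations}
Let $n\ge2$ and $1<p<\infty$. We write $B(z,r)$ for open balls, $B_r=B(0,r)$, and $H_\nu=\{x:\lan x,\nu\ran>0\}$ for a unit vector $\nu$. Given a domain $\Om$, we put $d(x)=\operatorname{dist}(x,\pa\Om)$.

\begin{definition}
A map $\A\in C^1(\R^n\sem\{0\};\R^n)$ belongs to $M_p(\alpha)$ if, for $\eta\ne0$, $\xi\in\R^n$ and $t>0$,
\[
\lan D\A(\eta)\xi,\xi\ran\ge\alpha^{-1}|\eta|^{p-2}|\xi|^2,\qquad |D\A(\eta)|\le\alpha|\eta|^{p-2},\qquad \A(t\eta)=t^{p-1}\A(\eta).
\]
We set $\A(0)=0$. A \emph{solution} (or $\A$-harmonic function) is a continuous $u\in W^{1,p}_{\rm loc}$ with $\nabla\cdot\A(\nabla u)=0$ weakly. Subsolutions and supersolutions are defined with $\ge$ and $\le$, and are also taken to be continuous.
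\end{definition}

This is the class considered in \cite{ALV2}. Except in Theorem \ref{D} we assume, as in \cite{HKM}, that $\A$ is \emph{odd}: $\A(-\eta)=-\A(\eta)$. The relevant invariant turns out to be the subspace
\[
\N=\{\nu\in\R^n:\ \eta\mapsto\lan\A(\eta),\nu\ran\text{ is linear}\}.
\]
If $p\neq2$, then $\N=\{0\}$ by homogeneity. Also $\N=\R^n$ exactly when $\A$ is linear.

We use the NTA conditions of Jerison and Kenig \cite{JK} in the following form.

\begin{definition}\label{nta}
A domain $\Om\subsetneq\R^n$ is \emph{NTA} if there are $M\ge2$ and $r_0>0$ such that the following hold for $z\in\pa\Om$ and $0<r<r_0$.
\begin{enumerate}
\item[(a)] Both $B(z,r)\cap\Om$ and $B(z,r)\sem\bar\Om$ contain balls of radius $r/M$.
\item[(b)] If $0<s<1$, any two points of $\Om\cap B(z,r)$ with $d\ge sr$ are joined by a chain of at most $M\log(2/s)$ balls whose doubles lie in $\Om\cap B(z,Mr)$.
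\end{enumerate}
An open set $E$ \emph{has normal} $\nu$ at $z$ if each compact subset of $H_{-\nu}$ lies in $(E-z)/s$ for all small $s>0$.
\end{definition}

Half-spaces, bounded Lipschitz domains and quasidisks are NTA. Our first result decides when Wolff's periodic solution exists.

\begin{mytheorem}\label{A}
Let $\A\in M_p(\alpha)$ be odd. Suppose that either
\begin{enumerate}
\item[(i)] $\Om=H_\nu$ with $\nu\notin\N$, or
\item[(ii)] $\Om=\R^n\sem\R^k$ with $1\le k\le n-2$ and $p>n-k$.
\end{enumerate}
Then there are a unit vector $\hat e\in\pa\Om$ and a bounded solution $\Psi$ in $\Om$, continuous on $\bar\Om$, with these properties. It has period $1$ in the direction $\hat e$ and is constant in the directions of $\pa\Om$ orthogonal to $\hat e$. It tends to $0$ uniformly as $d(x)\to\infty$, exponentially in case (i). Finally,
\[
\int_0^1\Psi(s\hat e)\,ds\ne0 .
\]
No such function exists in $H_\nu$ if $\nu\in\N$.
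\end{mytheorem}

The next theorem is our main result.

\begin{mytheorem}\label{B}
Let $\A\in M_p(\alpha)$ be odd, and let $\mu\neq0$ be any finite Borel measure on $\pa\Om$. Assume one of the following.
\begin{enumerate}
\item[(i)] $\Om$ is NTA and $\N=\{0\}$; the latter is automatic if $p\ne2$.
\item[(ii)] $\Om=\R^n\sem\R^k$ with $1\le k\le n-2$ and $p>n-k$.
\item[(iii)] $\Om$ is NTA, and $\R^n\sem\bar\Om$ has a normal outside $\N$ at $\mu$-almost every point.
\end{enumerate}
Then there are solutions $\hat u,\hat v:\Om\to(0,1]$ such that, for $\mu$-almost every $z\in\pa\Om$,
\begin{enumerate}
\item[(a)] $\liminf\hat u=0$ and $\limsup\hat u=1$ along every curve in $\Om$ tending to $z$;
\item[(b)] $\hat v(x)\to0$ as $x\to z$ in $\Om$, with no restriction on the approach.
\end{enumerate}
\end{mytheorem}

Thus for $p\ne2$ no measure supports a Fatou theorem. This covers surface measure, harmonic measure, and the Riesz measure of a positive solution vanishing on the boundary. A $\sigma$-finite measure can of course be replaced by an equivalent finite one.

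Say that \emph{Fatou's theorem holds} in a Lipschitz domain if every bounded solution has nontangential limits $\mathcal H^{n-1}$-almost everywhere.

\begin{mytheorem}\label{C}
Let $\A\in M_p(\alpha)$ be odd.
\begin{enumerate}
\item[(i)] Fatou's theorem holds in $H_\nu$ if and only if $\lan\A(\cdot),\nu\ran$ is linear.
\item[(ii)] Fatou's theorem holds in a given bounded Lipschitz domain if and only if $\A$ is linear.
\end{enumerate}
\end{mytheorem}

For example, let $\A(\eta)=\eta+\ep\eta_1^3|\eta|^{-2}e_1$ with $\ep\neq0$ small. Fatou's theorem holds in the half-spaces whose boundary is parallel to $e_1$. In all other half-spaces, and in the ball, some bounded solution diverges almost everywhere.

Without oddness the conclusion can be reversed.

\begin{mytheorem}\label{D}
Let $0<|b|<1$ and $\A=\nabla f$, where $f(\eta)=p^{-1}(|\eta|+b\eta_n)^p$. There is $\ep_0=\ep_0(n,b)>0$ such that Fatou's theorem holds in $\R^n_+$ whenever $|p-2|<\ep_0$.
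\end{mytheorem}

\begin{remark}
Section 6.4 of the September 2021 arXiv version of \cite{ALV2} asserts that almost everywhere divergent bounded solutions exist for these operators when $-1<b<0$ and $p>2$. By Theorem \ref{D} this cannot hold for $p$ near $2$. The gap series there uses multiples of $\Psi$ of both signs, and these need not be solutions unless $\A$ is odd.
\end{remark}

The paper is arranged as follows. Section \ref{s2} collects basic estimates. Section \ref{s3} proves Theorem \ref{A} without Martin functions, by the classical hodograph transform (compare \cite{IM}) in case (i) and by a capacity argument in case (ii). Section \ref{s4} shows that near $\mu$-almost every point there are compactly supported subsolutions with negative $\mu$-mean. For this we use tangent measures in the sense of Preiss \cite{P} and blow up a second time, at a point where an exterior ball touches the boundary. Section \ref{s5} iterates these subsolutions to prove Theorem \ref{B}. The idea of accumulating a drift over many scales is Wolff's, and it also underlies \cite{LMW}. Theorems \ref{C} and \ref{D} are proved in Section \ref{s6}.

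\section{Basic Estimates for $\A$-harmonic Functions}\label{s2}

The letter $c\ge1$ denotes constants depending only on $p,\alpha,n,k,M$. The letter $C$ may also depend on data fixed in the argument at hand. In this section $\Om$ is one of the domains of Theorem \ref{B}, with $r_0=\infty$ for $H_\nu$ and $\R^n\sem\R^k$. Its complement is uniformly $p$-fat.

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] The comparison principle and Harnack's inequality hold. A solution $u$ in $B(x,r)$ is $C^1$, and
\[
|\nabla u(x)|\le c\,r^{-n}\int_{B(x,r/2)}|\nabla u|\le c^2r^{-1}\osc_{B(x,r)}u .
\]
\item[(b)] Let $u$ be a subsolution in $O$ and $v$ a subsolution in an open set $G\subset O$. If the function equal to $\max(u,v)$ in $G$ and to $u$ in $O\sem G$ is continuous, it is a subsolution.
\item[(c)] A bounded subsolution $U$ has a least $\A$-harmonic majorant. It lies below every supersolution which majorizes $U$.
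\item[(d)] In a bounded open set with uniformly $p$-fat complement, such as $\Om\cap B(x,R)$, the Dirichlet problem with continuous data has a solution $u$ continuous on the closure. If the data are constant in $B(z,r)$, where $z$ is a boundary point and $r<r_0$, then $|u(x)-u(z)|\le c(|x-z|/r)^{1/c}\osc u$.
\end{enumerate}
\end{lemma}

\begin{proof}
See \cite[Chapters 3, 6 and 7]{HKM}. For (a), which does not require oddness, see also \cite{S,T}.
\end{proof}

Affine functions are solutions, so $|x|$ is a subsolution. Since $\A$ is odd, $U\mapsto-U$ interchanges subsolutions and supersolutions. The next lemma lets us pass from one subsolution to another across a spherical shell.

\begin{lemma}\label{glue}
There is $\lambda\ge10$, depending only on $M$, with the following property. Let $z\in\pa\Om$, $0<r<r_0/\lambda$, and $S=\{x:r\le|x-z|\le\lambda r\}$. Let $U_1,U_2$ be subsolutions in $\Om$, continuous on $S\cap\bar\Om$, with $|U_i-\xi|\le\delta$ there for a constant $\xi$. Then there is a subsolution $U$ in $\Om$, continuous on $S\cap\bar\Om$, such that
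\[
U=U_1\text{ for }|x-z|\le r,\qquad U=U_2\text{ for }|x-z|\ge\lambda r,\qquad -\delta\le U-\xi\le c\delta\text{ on }S.
\]
\end{lemma}

\begin{proof}
If $\Om$ is NTA, let $\lambda=5M$, choose $B(a,4r)\subset B(z,4Mr)\sem\bar\Om$, and put $K=\bar B(a,r)$. If $\Om=\R^n\sem\R^k$, let $\lambda=10$ and $K=\bar B(a,r)\cap\R^k$, where $a\in\R^k$ and $|a-z|=4r$.

Let $h$ be the solution in the interior of $S\sem K$ which equals $1$ on $K$ and $0$ on $\pa S$. By Lemma \ref{basic}(d) and Harnack's inequality, $h\ge1/c$ on $\pa B(z,2r)$. Hence $w=\xi-\delta+3c\delta h$ dominates $U_1$ and $U_2$ on that sphere, and lies below both on $\pa S$. In $S$ put $U=\max(U_1,w)$ inside the sphere and $U=\max(U_2,w)$ outside it. Now apply Lemma \ref{basic}(b).
\end{proof}

\section{Proof of Theorem \ref{A}}\label{s3}

Let $\pi$ be the orthogonal projection onto a subspace $E$. Then $\pi\A|_E$ is an odd operator of the same class on $E$, and its solutions $u$ give solutions $u\circ\pi$ in $\R^n$.

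Suppose $\lan\A,\nu\ran$ is linear on every two-dimensional subspace containing $\nu$. On each of these it agrees with its differential at $\nu$, so $\nu\in\N$. It therefore suffices to prove case (i) for $n=2$, and case (ii) for $k=1$.

The last assertion of the theorem is immediate. For a periodic solution, the mean of $\lan\A(\nabla\Psi),\nu\ran$ over a period does not depend on the height $y$. If $\nu\in\N$, this mean is a positive multiple of $m'(y)$, where $m(y)=\int_0^1\Psi(s\hat e+y\nu)\,ds$. So $m$ is affine and tends to $0$, whence $m\equiv0$.

\subsection{The Hodograph Plane}
Let $n=2$ and $\nu=e_2$, with coordinates $(x,y)$. For $\eta\neq0$ put
\[
a=\frac{\pa_1\A_1}{\pa_2\A_2},\qquad b=\frac{\pa_2\A_1+\pa_1\A_2}{\pa_2\A_2},\qquad
\sigma=\begin{pmatrix}1&-b\\0&a\end{pmatrix},\qquad \mathcal Lh=\nabla\cdot(\sigma\nabla h).
\]
The matrix $\sigma(\eta)$ is bounded, uniformly elliptic, continuous for $\eta\ne0$, and homogeneous of degree $0$. In the coordinates $t=\log|\eta|$, $\theta=\arg\eta$, the equation $\mathcal Lh=0$ takes the form $\nabla\cdot(\tilde\sigma(\theta)\nabla h)=0$, with $\tilde\sigma$ continuous and elliptic.

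\begin{lemma}\label{hodo}
Let $D$ be a bounded Jordan domain containing $0$. There is a solution $u$ in $\R^2_+$, of class $C^1$ up to the boundary and $1$-periodic in $x$, such that $|\nabla u|\le Ce^{-y/C}$ and $\nabla u(\cdot,0)$ is a homeomorphism of $\R/\mathbb Z$ onto $\pa D$. The image $\omega$ of Lebesgue measure under this homeomorphism satisfies
\begin{equation}\label{mean}
\int\eta_1\,d\omega=\int\A_2\,d\omega=0,\qquad \int h\,d\omega=h(0)
\end{equation}
for every $h\in C(\bar D)$ with $\mathcal Lh=0$ in $D$.
\end{lemma}

\begin{proof}
Put $Y_0=-t+\phi(\theta)$, and determine $\phi'$ by requiring the $\theta$-component of $J=\tilde\sigma^T\nabla Y_0$ to be constant. One value of the constant makes $\phi$ periodic. Then $J$ is divergence free, and its outward flux across a circle is $-\int_0^{2\pi}\lan J,\nabla Y_0\ran\,d\theta<0$.

Subtract from $Y_0$ the solution of the transposed equation in $D$ with the same boundary values, and normalize. We obtain a Green function $Y>0$, continuous on $\bar D\sem\{0\}$, with
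\[
\nabla\cdot(\sigma^T\nabla Y)=-\delta_0,\qquad Y|_{\pa D}=0,\qquad Y=-c_0\log|\eta|+O(1),\quad c_0>0.
\]
Using subscripts for $\eta$-derivatives, define its conjugate $X$ by
\begin{equation}\label{conj}
X_1=bY_1-aY_2,\qquad X_2=Y_1 .
\end{equation}
Then $X$ has period $-1$ around the origin. The Jacobian of $(X,Y)$ is $j=-\lan\sigma\nabla Y,\nabla Y\ran$, so $|\nabla X|^2+|\nabla Y|^2\le -cj$.

Thus $F=e^{2\pi i(X+iY)}$ is single valued, and $\bar F$ is quasiregular in $D\sem\{0\}$. It tends to $0$ at the origin, where the singularity is removable. This is its only zero, and it has index $1$. Also $|F|\to1$ at $\pa D$. By the Sto\"ilow factorization \cite[Chapter 5]{AIM}, $\bar F$ is a quasiconformal homeomorphism of $D$ onto the unit disk. Since $D$ is a Jordan domain, it extends to a homeomorphism of the closures.

Put $\eta(x,y)=F^{-1}(e^{2\pi i(x+iy)})$. This map is continuous for $y\ge0$, $1$-periodic in $x$, and satisfies $0<|\eta|\le Ce^{-y/C}$. It is a local inverse of $(X,Y)$ and belongs to $W^{1,2}_{\rm loc}$. Almost everywhere,
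\[
\pa_x\eta_1=Y_2/j,\qquad \pa_y\eta_1=\pa_x\eta_2=-Y_1/j,\qquad \pa_y\eta_2=X_1/j .
\]
Hence $\eta=\nabla u$ for some $u$. By \eqref{conj},
\[
\nabla\cdot\A(\nabla u)=\pa_2\A_2\,(au_{xx}+bu_{xy}+u_{yy})=0 .
\]
The integrals $\int_0^1u_x\,dx$ and $\int_0^1\A_2(\nabla u)\,dx$ are independent of $y$ and tend to $0$. So $u$ is periodic and the first two identities in \eqref{mean} hold.

If $\mathcal Lh=0$ in $D$, there is $\tilde h\in W^{1,2}_{\rm loc}(D)$ with $\nabla\tilde h=(-ah_2,\,h_1-bh_2)$. The chain rule for quasiconformal maps gives
\[
\pa_y\,h(\nabla u)=h_1u_{xy}-h_2(au_{xx}+bu_{xy})=\pa_x\,\tilde h(\nabla u).
\]
Therefore $\int_0^1h(\nabla u)\,dx$ is independent of $y$. Let $y\to0$ and $y\to\infty$.
\end{proof}

\subsection{The Half-Space}
Assume that $\A_2$ is not linear. It is enough to find $D$ with $\int\eta_2\,d\omega\neq0$. Indeed, this integral is the derivative at $y=0$ of $\int_0^1u(x,y)\,dx$. So this mean is not constant, and we may take $\Psi=u(x,y+y_0)-\lim_{y\to\infty}u$ for a suitable $y_0$.

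The function $\A_2(1,\cdot)$ increases from $-\infty$ to $\infty$. Let $s$ be its zero, and put $\ell(\eta)=\eta_2-s\eta_1$. By oddness, $\A_2$ vanishes on the whole line $\{\ell=0\}$. Hence
\[
\A_2=\kappa\,\ell,
\]
where $\kappa$ is positive and continuous on $\R^2\sem\{0\}$, even, and homogeneous of degree $p-2$. By \eqref{mean}, for each constant $\kappa_0$,
\[
\int(\kappa-\kappa_0)\,\ell\,d\omega=-\kappa_0\int\eta_2\,d\omega .
\]
So we need only make the left side nonzero.

\smallskip
\emph{The case $p\neq2$.} The curve $\{\kappa(\eta)=\exp(\ell(\eta)/|\eta|)\}$ meets each ray from $0$ exactly once and bounds a star-shaped Jordan domain $D$. On $\pa D$ we have $(\kappa-1)\ell>0$ except at two points. Since $\omega$ has no atoms, $\int(\kappa-1)\ell\,d\omega>0$.

\smallskip
\emph{The case $p=2$.} Measure angles so that $\{\ell>0\}=\{0<\theta<\pi\}$. Now $\kappa=\kappa(\theta)$ is $\pi$-periodic and not constant. Choose $\theta_1\in(0,\pi)$ with $\kappa(\theta_1)\ne\kappa(0)$, and choose $\kappa_0$ strictly between these two values. Let $P=\pm(\kappa-\kappa_0)\ell$, with the sign which makes $P>0$ on the ray $\theta=\theta_1$. For small $\ep$, $P$ is negative on the three rays $\theta=\ep$, $\pi-\ep$, $\pi+\theta_1$. These divide the plane into closed sectors $\Gamma$ of opening less than $\pi$.

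We claim that in each $\Gamma$ there is a solution of $\mathcal Lg=0$ with
\begin{equation}\label{sector}
g\approx|\eta|^{1+\delta}\quad\text{on }\Gamma,
\end{equation}
for some $\delta>0$ common to the three sectors. The functions $\eta_1$ and $\A_2$ are solutions, since $\sigma\nabla\eta_1=(1,0)$ and $\sigma\nabla\A_2=(-\pa_2\A_1,\pa_1\A_1)$. The map $\eta\mapsto(\eta_1,\A_2(\eta))$ is an odd homeomorphism, homogeneous of degree $1$. So it sends $\Gamma$ to a closed sector containing no line. Hence some linear combination of $\eta_1$ and $\A_2$ is positive on $\Gamma\sem\{0\}$.

For $g=e^{\beta t}\phi(\theta)$, the equation $\mathcal Lg=0$ is a first order linear system of ODEs for $\phi$ and $\beta\tilde\sigma_{21}\phi+\tilde\sigma_{22}\phi'$. Its coefficients are continuous in $(\theta,\beta)$. We have found a solution with $\phi>0$ on a closed interval for $\beta=1$. So there is one for every $\beta$ near $1$, and \eqref{sector} follows.

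For large $R$ let $D=\{P>-1\}\cap B_R$, a star-shaped Jordan domain. Let $h$ solve $\mathcal Lh=0$ in $D$ with boundary values $(2|\eta|/R-1)^+$. Since $P=-1$ on $\pa D\cap B_R$, \eqref{mean} gives
\begin{equation}\label{Pest}
\int P\,d\omega\le-1+CR\,h(0).
\end{equation}

Extended by $0$, the function $h$ is a nonnegative subsolution of $\mathcal L$ in $B_{R/2}$. It vanishes on the three rays outside a disk $B_{r_1}$, where $r_1$ is independent of $R$. Put $h^*(r)=\max_{\bar B_r}h$. Comparison with $h^*(r_1)+CR^{-1-\delta}g$ in each $\Gamma\cap B_{R/2}$ yields
\[
h^*(2r_1)\le h^*(r_1)+CR^{-1-\delta}.
\]
On the other hand, $h$ vanishes on a fixed segment in $B_{2r_1}$. Comparison with the capacitary potential of that segment gives $h^*(r_1)\le(1-1/C)h^*(2r_1)$. Thus $h(0)\le CR^{-1-\delta}$, and \eqref{Pest} shows that $\int P\,d\omega<0$ for large $R$. This proves case (i).

\subsection{Planes of Higher Codimension}
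Now $k=1$ and $p>n-1\ge2$. We work on the cylinder $(\R/\mathbb Z)\times\R^{n-1}$, with points $(x_1,x'')$ and axis $\Gamma=\{x''=0\}$. An arc of $\Gamma$ is uniformly $p$-fat, but has zero $2$-capacity. The proof exploits this difference.

For a finite union $K\subset\Gamma$ of closed arcs, let $R_K$ be the space of $w\in W^{1,p}_{\rm loc}$ with $\nabla w\in L^p$ which vanish quasi-everywhere on $K$. It is a reflexive Banach space with norm $\|\nabla w\|_p$. Let $g$ be bounded and continuous with $\nabla g\in L^p$. By the Browder--Minty theorem there is a unique $u\in g+R_K$ with
\begin{equation}\label{weak}
\int\lan\A(\nabla u),\nabla w\ran=0\qquad\text{for all }w\in R_K .
\end{equation}
Testing with truncations gives the maximum and comparison principles, including in the regions $\{|x''|>t\}$. So $u$ is bounded. It is continuous, equals $g$ on $K$, and is a solution off $K$. Harnack's inequality on the connected sets $\{|x''|=2t\}$ shows that $u$ has a uniform limit $\xi(u)$ as $|x''|\to\infty$. We must find $u$ with $\xi(u)\ne\int_\Gamma u$.

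Let $K$ consist of two disjoint arcs, and let $u$ equal $0$ on one and $1$ on the other. Then $\nabla u\ne0$ at some point of $\Gamma\sem K$. Choose a small ball $B$ centered there, such that $2\bar B$ misses $K$ and $\nabla u\neq0$ on $2\bar B$. Let $K'=\Gamma\cap\frac12\bar B$, and let $\phi\in C_0^\infty(B)$ equal $1$ on $K'$. For $0<\ep<1$, let $u_\ep$ solve \eqref{weak} for the set $K\cup K'$ and the data $u+\ep\phi$. The function $v=u_\ep-u$ does not depend on the choice of $\phi$, and $0\le v\le\ep$. In particular
\begin{equation}\label{gain}
\int_\Gamma v\ge\ep\,\mathcal H^1(K').
\end{equation}

Test both equations with $v-\ep\phi$ and subtract. Ellipticity and Young's inequality give
\[
I:=\int\big(|\nabla u|^{p-2}|\nabla v|^2+|\nabla v|^p\big)\le c\ep^2\int|\nabla u|^{p-2}|\nabla\phi|^2+c\ep^p\int|\nabla\phi|^p .
\]
Since $p>2$, and $\int|\nabla\phi|^2$ can be made arbitrarily small, $I=o(\ep^2)$ as $\ep\to0$.

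Next test the equation for $u$ with $uv^2\in R_K$. As $0\le u\le1$, we get $\int|\nabla u|^pv^2\le cI$. Hence $\|v\|_{L^2(2B)}=o(\ep)$.

Near $\pa B$ we have $|\nabla u|+|\nabla u_\ep|\approx1$, uniformly in $\ep$, by Lemma \ref{basic}(a). So $v$ solves a uniformly elliptic linear equation in divergence form there, and Moser's local estimate gives $\max_{\pa B}v=o(\ep)$. By comparison, $v\le\max_{\pa B}v$ outside $B$. Thus $\xi(u_\ep)-\xi(u)=o(\ep)$. In view of \eqref{gain}, for small $\ep$ one of $u-\xi(u)$ and $u_\ep-\xi(u_\ep)$ has nonzero mean on $\Gamma$. This completes the proof of Theorem \ref{A}. \qed

\section{Subsolutions with Negative Mean}\label{s4}

Let $\mathcal S(\Om)$ be the class of continuous functions on $\bar\Om$ with compact support which are subsolutions in $\Om$.

\subsection{Flat Boundaries}
In this subsection $\Om$ is $H_\nu$, or $\R^n\sem\R^k$ with $p>n-k$. Put
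\[
W(L,T)=\{x\in\bar\Om:\ \big||x|-L\big|\le5\lambda T,\ d(x)\le5\lambda T\}.
\]

\begin{lemma}\label{cut}
Let $\mu$ be a Radon measure on $\bar\Om$ with $\int U\,d\mu\ge0$ for all $U\in\mathcal S(\Om)$. Let $\Phi$ be a solution, continuous on $\bar\Om$, with $|\Phi|\le1$ everywhere and $|\Phi|\le\delta\le1$ where $d\ge T$. If $L\ge5\lambda T$, then
\[
\Big|\int_{B_L}\Phi\,d\mu\Big|\le c\,\mu(W(L,T))+c\,\delta\,\frac LT\,\mu(B_{cL}).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{glue} there is $\psi\in\mathcal S(\Om)$ with
\[
\psi=\delta(|x|-L)/T\ \text{ in }B_{2L},\qquad |\psi|\le c\delta L/T,\qquad\psi=0\ \text{ outside }B_{2\lambda L}.
\]
The same lemma gives, for each $z\in\pa\Om$, a subsolution with values in $[-1,c]$ which equals $2$ in $B(z,5T)$ and $-1$ outside $B(z,5\lambda T)$. Let $w$ be the maximum of these functions as $z$ runs over a finite $T$-net in $\pa\Om\cap\pa B_L$. Then $w\ge2$ on $\{||x|-L|\le T,\ d\le T\}$, and $w=-1$ off $W(L,T)$. Define
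\[
U=\begin{cases}\max(\Phi,w),&|x|\le L-T,\\ \max(\Phi,\psi,w),&L-T\le|x|\le L+T,\\ \max(\psi,w),&|x|\ge L+T.\end{cases}
\]
On the inner sphere $\psi=-\delta\le\max(\Phi,w)$. On the outer sphere $\psi=\delta$, so $\Phi\le\max(\psi,w)$. Hence $U\in\mathcal S(\Om)$ by Lemma \ref{basic}(b). Inspecting the three regions, we find
\[
|U-\Phi\mathbf 1_{B_L}|\le c\,\mathbf 1_{W(L,T)}+c\,\delta(L/T)\mathbf 1_{B_{cL}} .
\]
Integrate, and repeat the argument with $-\Phi$.
\end{proof}

\begin{lemma}\label{flat}
Let $\mu\ne0$ be a Radon measure with $\mu(B_R)\le CR^\tau$ for all $R\ge1$. Suppose that either
\begin{enumerate}
\item[(i)] $\Om=H_\nu$, $\nu\notin\N$, and $\mu$ is carried by $\{x\in\Om:d(x)\ge1\}$, or
\item[(ii)] $\Om=\R^n\sem\R^k$ as in Theorem \ref{A}, and $\mu$ is carried by $\R^k$.
\end{enumerate}
Then $\int U\,d\mu<0$ for some $U\in\mathcal S(\Om)$.
\end{lemma}

\begin{proof}
Suppose not. Take $\Psi$ from Theorem \ref{A}, with $|\Psi|\le1$. We shall apply Lemma \ref{cut} to $\Phi(x)=\Psi(x/h+s\hat e)$, $h>0$, and average over $s\in[0,1]$.

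In case (ii), choose $L$ with $\mu(B_L)>0=\mu(\pa B_L)$. For fixed $T$ we may let $\delta\to0$ as $h\to0$. Thus
\[
\Big|\int_0^1\Psi(s\hat e)\,ds\Big|\,\mu(B_L)\le c\,\mu(W(L,T)).
\]
Letting $T\to0$ gives a contradiction.

In case (i), normalize so that $|\Psi|\le e^{-\beta d}$ with $\beta>0$. Put $m(y)=\int_0^1\Psi(s\hat e+y\nu)\,ds$. There is an integer $q>2\tau$ with
\[
m_q:=\int_0^\infty y^{q-1}m(y)\,dy\ne0 .
\]
Otherwise, for large $q$, the Laplace transform of $y^qm(y)$ would vanish to infinite order at $0$, where it is analytic. This would force $m\equiv0$. Set
\[
F(L)=\int_{B_L}d(x)^{-q}\,d\mu,\qquad I(h,L)=\int_{B_L}m(d(x)/h)\,d\mu .
\]
Then $F$ is nondecreasing, eventually positive, and $O(L^\tau)$. Moreover
\begin{equation}\label{mellin}
m_qF(L')=\int_0^\infty I(h,L')\,h^{-q-1}\,dh .
\end{equation}
Let $L$ be large, $L\le L'\le2L$, and $T=L^{1/(4q+4)}$. We split the integral into three parts.

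For $h\ge L^{1/2}$ we use $|I|\le CL^\tau$. This part is $O(L^{\tau-q/2})=o(1)$.

For $h\le1/T$ we use $|I|\le CL^\tau e^{-\beta/h}$, which holds because $d\ge1$ on the support of $\mu$. This part is $O(L^\tau e^{-\beta T/2})=o(1)$.

For $1/T\le h\le L^{1/2}$, Lemma \ref{cut}, with $hT$ in place of $T$ and $\delta=e^{-\beta T}$, gives
\[
|I(h,L')|\le c\,\mu(W(L',hT))+Ce^{-\beta T}L^{\tau+1}.
\]
The last term contributes $o(1)$ to \eqref{mellin}. We average the other term over $L'$:
\[
\frac1L\int_L^{2L}\mu(W(L',hT))\,dL'\le c\,\frac{hT}L\,\mu(B_{3L}\cap\{d\le5\lambda hT\})\le C\,\frac{(hT)^{q+1}}L\,F(3L).
\]
Its contribution is at most $CT^{q+1}L^{-1/2}F(3L)$. Altogether
\[
|m_q|F(L)\le CL^{-1/4}F(3L)+o(1)\qquad\text{as }L\to\infty .
\]
Hence $F(3L)/F(L)\to\infty$, which contradicts $F(L)=O(L^\tau)$.
\end{proof}

\subsection{Blow-ups}

\begin{lemma}\label{blow}
Let $\mu$ be a finite measure on $\R^n$ with $\limsup_{s\to0}s^{-\tau}\mu(B(z,s))=\infty$. There are $s_j\to0$ such that the measures $\mu_j=\mu(z+s_j\,\cdot\,)/\mu(B(z,s_j))$ converge weakly to a measure $\mu_*\ne0$, and
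\begin{equation}\label{growth}
\mu_j(B_1)=1,\qquad\mu_j(B_R)\le2R^\tau\quad\text{for }R\ge1 .
\end{equation}
Suppose in addition that an open set $E$ with $\mu(E)=0$ has normal $\nu\notin\N$ at $z$. Then there is $U\in C_c(\R^n)$ with $\int U\,d\mu_*<0$ such that, for large $j$, $U((\cdot-z)/s_j)$ is a subsolution outside a compact subset of $E$.
\end{lemma}

\begin{proof}
Choose $s_j\ge1/j$ at which $s^{-\tau}\mu(B(z,s))$ is at least half its supremum over $s\ge1/j$. Then $s_j\to0$ and \eqref{growth} holds. Pass to a weakly convergent subsequence.

Under the additional hypothesis, $\mu_*$ is carried by $\bar H_\nu$. Apply Lemma \ref{flat}(i) in the half-space $H_\nu-\nu$, and extend the resulting $U$ to a function in $C_c(\R^n)$. It is a subsolution off the compact set $\supp U\cap\{\lan x,\nu\ran\le-1\}$, which lies in $(E-z)/s_j$ for large $j$.
\end{proof}

From now on $\Om$ and $\mu$ are as in Theorem \ref{B}. Call $z\in\pa\Om$ \emph{$\gamma$-good} if for arbitrarily small $r$ there is $U\in\mathcal S(\Om)$ with
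\begin{equation}\label{good}
|U|\le1,\qquad\supp U\subset B(z,r),\qquad\int U\,d\mu<-\gamma\,\mu(\bar B(z,\lambda r)).
\end{equation}
For fixed $U$ and $r$ this is an open condition on $z$, so the $\gamma$-good points form a $G_\delta$ set.

\begin{proposition}\label{aegood}
At $\mu$-almost every $z$ there is $\gamma>0$ such that $z$ is $\gamma$-good.
\end{proposition}

\begin{proof}
For $\mu$-almost every $z$ we have $\liminf_{s\to0}s^{-n}\mu(B(z,s))>0$; see \cite[Chapter 2]{M}. So Lemma \ref{blow} applies with $\tau=n+1$. Fix such a $z$, and put $\Om_j=(\Om-z)/s_j$. Suppose that $z$ is not $\gamma$-good for any $\gamma>0$. By \eqref{growth},
\begin{equation}\label{jensen}
\liminf_{j\to\infty}\int U_j\,d\mu_j\ge0
\end{equation}
whenever the functions $U_j\in\mathcal S(\Om_j)$ are uniformly bounded and supported in a fixed ball.

In case (ii) of Theorem \ref{B} we have $\Om_j=\Om$, and \eqref{jensen} contradicts Lemma \ref{flat}(ii) for $\mu_*$. In case (iii) it contradicts Lemma \ref{blow} with $E=\R^n\sem\bar\Om$, at almost every $z$. It remains to treat case (i).

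Choose $B(a_j,1/M)\subset B_1\sem\bar\Om_j$. Let $z_j$ be a point of $\pa\Om_j$ nearest to $a_j$, and put $\rho_j=|z_j-a_j|\in[1/M,1]$. Then $B(a_j,\rho_j)$ misses $\bar\Om_j$, and $|z_j|\le2$. We may assume that $a_j\to a$, $\rho_j\to\rho$ and $z_j\to z_*$. So $z_*\in\pa B(a,\rho)$ and $\mu_*(B(a,\rho))=0$. We claim that there are $A,\Lambda<\infty$ with
\begin{equation}\label{heavy}
\mu_*(\bar B(z_*,s))\ge s^\Lambda/A\qquad\text{for }0<s<1 .
\end{equation}

Put $R_1=6M$, $G=\Om_j\cap B_{R_1}$ and $K=2R_1^{n+1}+1$. Let $g:[0,\infty)\to[-K,1]$ be continuous, equal to $-K$ on $[0,1]$, to $1$ on $[2,4]$, and to $-1$ on $[5,\infty)$. Let $w$ be the solution in $G$ with boundary values $g(|x|)$. By Lemma \ref{basic}(d) there is $\delta>0$, independent of $j$, such that $w>0$ at the points of $\bar\Om_j\cap\pa B_3$ within distance $\delta$ of $\pa\Om_j$.

Let $h$ be the solution in $G$ with continuous boundary values in $[0,1]$, equal to $1$ in $B(z_j,s/2)$ and to $0$ outside $B(z_j,s)$. By Lemma \ref{basic}(d) and Definition \ref{nta}(a), $h\ge1/2$ at some point of $B(z_j,s)$ whose distance from $\pa\Om_j$ is at least $s/c$. By Definition \ref{nta}(b) and Harnack's inequality, there are $A$ and $\Lambda$, independent of $j$ and $s$, such that $As^{-\Lambda}h>K$ on the rest of $\bar\Om_j\cap\pa B_3$.

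Thus the subsolution $u=\max(w,As^{-\Lambda}h-K)$ is positive on $\bar\Om_j\cap\pa B_3$ and negative on $\bar G\cap\pa B_{R_1}$. Define $U_j=u$ in $B_3$, $U_j=u^+$ in $B_{R_1}\sem B_3$, and $U_j=0$ elsewhere. Then $U_j\in\mathcal S(\Om_j)$, and on $\pa\Om_j$
\[
U_j\le-K\mathbf 1_{B_1}+\mathbf 1_{B_{R_1}}+As^{-\Lambda}\mathbf 1_{B(z_j,s)} .
\]
By \eqref{growth}, $\int U_j\,d\mu_j\le-1+As^{-\Lambda}\mu_j(B(z_j,s))$. Now \eqref{jensen} gives \eqref{heavy}.

By \eqref{heavy} we can apply Lemma \ref{blow} a second time, to $\mu_*|_{B_4}$ at the point $z_*$, with $\tau=\Lambda+1$ and $E=B(a,\rho)$. The normal of $E$ at $z_*$ is not in $\N=\{0\}$. After rescaling we obtain $U\in C_c(B_4)$ with $\int U\,d\mu_*<0$ which is a subsolution outside a compact subset of $B(a,\rho)$. For large $j$ that compact set lies in $B(a_j,\rho_j)$, so $U\in\mathcal S(\Om_j)$. This contradicts \eqref{jensen}.
\end{proof}

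\section{Proof of Theorem \ref{B}}\label{s5}

In this section ``open'' means relatively open in $\bar\Om$, and boundaries of open sets are relative as well.

\subsection{Lemmas on Barriers}

\begin{lemma}\label{raise}
Let $O$ be open. Let $V$ be a supersolution in $\Om$ which is positive and continuous on $\Om\cup O$. For each $\ep>0$ there is a function $V'$ with the same properties, equal to $V$ outside a compact subset of $O$, such that $\mu(O\cap\{V'\le2\})<\ep$.
\end{lemma}

\begin{proof}
Call a function \emph{admissible} if it has the properties of $V$ and equals $V$ outside a compact subset of $O$. By Proposition \ref{aegood} there are $\gamma\in(0,1)$ and a compact set $F\subset O$ of $\gamma$-good points with $\mu(O\sem F)<\ep/2$. Put $J(W)=\int_FW^{-1}\,d\mu$. Since $\mu(F\cap\{W\le2\})\le2J(W)$, it suffices to show that for each admissible $W$ there is an admissible $W'$ with
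\begin{equation}\label{contract}
J(W')\le(1-\gamma^2/32)\,J(W).
\end{equation}

Let $\theta>0$ be small. The density and covering theorems for Radon measures \cite[Chapter 2]{M} give finitely many disjoint balls $B^i=\bar B(z_i,\lambda r_i)$, with $z_i\in F$, $\lambda r_i<r_0$ and $B^i\cap\bar\Om\subset O$, such that:
\begin{itemize}
\item \eqref{good} holds for $z_i$, $r_i$ and some $U_i$;
\item $|W/W(z_i)-1|\le\theta$ on $B^i\cap\bar\Om$, and $\mu(B^i\sem F)\le\theta\mu(B^i)$;
\item $\sum_i\int_{F\cap B^i}W^{-1}\,d\mu\ge J(W)/2$.
\end{itemize}
Put $t=\gamma/4$. Apply Lemma \ref{glue}, for supersolutions, to $W(z_i)(1-tU_i)$ and $W$. We obtain an admissible $W'$, equal to $W$ outside the balls $B^i$, with
\[
|W'/W(z_i)-(1-tU_i)|\le c\theta\quad\text{on }B^i\cap\bar\Om .
\]
Consequently
\[
W(z_i)\int_{F\cap B^i}\frac{d\mu}{W'}\le\int_{B^i}(1+tU_i+2t^2+c\theta)\,d\mu\le\Big(1-\frac{\gamma^2}8+c\theta\Big)\mu(B^i).
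\]
On the other hand, $W(z_i)\int_{F\cap B^i}W^{-1}\,d\mu\ge(1-2\theta)\mu(B^i)$. If $\theta$ is small enough, the integral over each $F\cap B^i$ has been multiplied by at most $1-\gamma^2/16$. This gives \eqref{contract}.
\end{proof}

For $z\in\pa\Om$ and $r>0$, let $h_{z,r}$ be the solution in $\Om\cap B(z,r)$ with boundary values $|x-z|/r$, extended by $1$. It is a supersolution in $\Om$, continuous on $\bar\Om$, with $0\le h_{z,r}\le1$ and $h_{z,r}(z)=0$.

\begin{lemma}\label{layer}
Let $O\subsetneq\bar\Om$ be open and $0<\ep<1/2$. There are open sets $O'\subset G\subset O$ with $\mu(O\sem O')=0$, and a subsolution $U:\Om\to[0,1]$, such that
\[
U=0\ \text{ in }\Om\sem O\text{ and in }\Om\cap O',\qquad U=1-2\ep\ \text{ on }\Om\cap\pa G .
\]
\end{lemma}

\begin{proof}
For $z\in O\cap\pa\Om$ let $r(z)=\min\{1,\frac12\operatorname{dist}(z,\bar\Om\sem O)\}$. The open sets $\{h_{z,r(z)}<\ep\}$ cover $O\cap\pa\Om$. Exhausting by compact sets, we find a subcover whose centers $z_i$ have no accumulation point in $O$. The balls $B(z_i,r(z_i))$ are then locally finite in $\Om\cup O$. So
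\[
V_1=\ep+\min\big(1,\inf_ih_{z_i,r(z_i)}\big)
\]
is a supersolution, positive and continuous on $\Om\cup O$, and equal to $1+\ep$ in $\Om\sem O$. Put $G=\{x\in O:V_1(x)<2\ep\}$. Then $G\supset O\cap\pa\Om$, and $V_1=2\ep$ on $\Om\cap\pa G$.

Let $a_i=1+1/i$. Given $V_i$, apply Lemma \ref{raise} in the open set
\[
G^i=\{x\in G:V_i(x)<a_i,\ d(x)<1/i\}
\]
to get $V_{i+1}$ with $\mu(G^i\cap\{V_{i+1}\le2\})<2^{-i}$. Locally in $\Om$ the sequence $(V_i)$ is eventually constant. Its limit $V$ is a positive supersolution, equal to $V_1$ off $G$.

Let $O'=\bigcup_i\{x\in G:V_i(x)>a_i\}$. No change is made on $\{V_i>a_i\}$ after step $i$, so $V>1$ in $\Om\cap O'$. A point of $(G\sem O')\cap\pa\Om$ satisfies $V_{i+1}\le a_{i+1}$ for every $i$. It must lie in $G^i$, for otherwise $V_{i+1}=V_i\ge a_i$ there. Hence $\mu(G\sem O')<2^{-i}$ for every $i$. Take $U=(1-V)^+$.
\end{proof}

\subsection{Construction of Examples}
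Fix $\delta_0>0$ so small that $O_1=\{x\in\bar\Om:d(x)<\delta_0\}$ does not contain $\Om$. Given $O_j$, apply Lemma \ref{layer} with $\ep=2^{-j-1}$ to obtain $O_j'$, $G_j$ and $U_j$. Put
\[
O_{j+1}=O_j'\cap\{d<\delta_0/(j+1)\}.
\]
The set $Z=\pa\Om\cap\bigcap_jO_j$ has full $\mu$-measure. The sets $\{U_j>0\}\subset O_j\sem O_{j+1}$ are pairwise disjoint and locally finite in $\Om$. Therefore
\[
\underline u=\max_{j\text{ odd}}U_j\qquad\text{and}\qquad\overline u=1-\max_{j\text{ even}}U_j
\]
are a subsolution and a supersolution with $0\le\underline u\le\overline u\le1$. By Lemma \ref{basic}(c) there is a solution $\hat u$ between them. On $\Om\cap\pa G_j$ we have $\hat u\ge1-2^{-j}$ if $j$ is odd, and $\hat u\le2^{-j}$ if $j$ is even.

Let $\Gamma:[0,1)\to\Om$ be a curve tending to $z\in Z$. For large $j$ it starts outside $G_j$. It ends inside $G_j$, because $G_j$ is open and contains $z$. So $\Gamma(t_j)\in\pa G_j$ for some $t_j$. Since $d(\Gamma(t_j))\le\delta_0/j$, we have $t_j\to1$. This proves (a), and $\hat u>0$ by Harnack's inequality.

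Let $\hat v$ be the least $\A$-harmonic majorant of $U_1$. Since $\Om$ is connected, $\Om\cap\pa G_1\neq\emptyset$. So $U_1\not\equiv0$ and $0<\hat v\le1$. If $z\in Z$ and $r$ is so small that $\bar\Om\cap B(z,r)\subset O_1'$, then $U_1\le h_{z,r}$. Hence $\hat v\le h_{z,r}$, which proves (b). \qed

\section{Operators for which Fatou's Theorem Holds}\label{s6}

We write $x=(x',y)\in\R^{n-1}\times(0,\infty)$ for points of $\R^n_+$.

\subsection{Proof of Theorem \ref{C}}
(i) If $\nu\notin\N$, apply Theorem \ref{B}(iii) to a finite measure equivalent to $\mathcal H^{n-1}$.

Conversely, let $\nu=e_n$ and $\A_n(\eta)=\lan\zeta,\eta\ran$ with $\zeta=(\zeta',\zeta_n)$. Then $p=2$ and $\zeta_n>0$. Let $u$ be a bounded solution. We first integrate by parts against the height, as is done for linear equations in \cite{KKPT}. For $\phi\in C_0^\infty(\R^n)$ and $t>0$, the test function $(y-t)^+\phi^2u$ gives
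\[
\int(y-t)^+\phi^2\lan\A(\nabla u),\nabla u\ran=-\frac12\int_{y>t}\phi^2\lan\zeta,\nabla(u^2)\ran-2\int(y-t)^+\phi u\lan\A(\nabla u),\nabla\phi\ran .
\]
The first term on the right is bounded independently of $t$, after an integration by parts. The second can be absorbed, up to a bounded error. So $y|\nabla u|^2$ is integrable on bounded subsets of $\R^n_+$. The measure $y|\nabla u|^2dx$ gives no mass to the boundary. By the density theorem for Hausdorff measures, for almost every $x'$,
\[
E(r):=r^{1-n}\int_{B((x',0),r)\cap\R^n_+}y|\nabla u|^2\to0\qquad\text{as }r\to0 .
\]

Let $u_0$ be a weak-$*$ limit of $u(\cdot,t_i)$ for some $t_i\to0$. Take a Lebesgue point $x'$ of $u_0$ at which $E(r)\to0$. Let $\phi_r$ be a standard mollifier of radius $r$ centered at $x'$, and put $g(y)=\int u(\cdot,y)\phi_r$. With $\A'=(\A_1,\dots,\A_{n-1})$, the equation gives
\[
\zeta_n\,g''(y)=\int_{\R^{n-1}}\lan\A'(\nabla u)+u_y\zeta',\nabla\phi_r\ran .
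\]
By Taylor's formula and the Cauchy--Schwarz inequality,
\[
\Big|\int u_0\phi_r-g(r)+rg'(r)\Big|\le\int_0^ry|g''(y)|\,dy\le CE(2r)^{1/2}.
\]
Fix $a\ge1$. By Lemma \ref{basic}(a), both $r|g'(r)|$ and the oscillation of $u(\cdot,r)$ on $\{|z'-x'|\le ar\}$ are at most $CE(4ar)^{1/2}$. Thus $u$ has the nontangential limit $u_0(x')$.

\smallskip
(ii) If $\A$ is linear, a linear change of variables turns solutions into harmonic functions in a bounded Lipschitz domain. These have nontangential limits almost everywhere for harmonic measure \cite{HW}, and hence for surface measure \cite{Da}.

If $\A$ is not linear, choose a unit vector $\xi\perp\N$. Let $\nu(x)$ be the inner normal of $\Om$, which exists almost everywhere. By the divergence theorem,
\[
\int_{\pa\Om}\lan x,\xi\ran\lan\nu(x),\xi\ran\,d\mathcal H^{n-1}=-|\Om|\ne0 .
\]
So $\{x:\nu(x)\notin\N\}$ has positive surface measure. Apply Theorem \ref{B}(iii) to surface measure restricted to this set. \qed

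\subsection{Proof of Theorem \ref{D}}
Put $q(\eta)=|\eta|+b\eta_n$ and $\A^p=q^{p-1}\nabla q$. For $3/2\le p\le3$ we have $\A^p\in M_p(\alpha)$ with $\alpha=\alpha(n,b)$, and the constants in Lemma \ref{basic}(a) are uniform in $p$. So in this proof $c$ depends only on $n$ and $b$. The decisive fact is the formula
\begin{equation}\label{sign}
\A^2_n(\eta)=(1+b^2)\eta_n+b\big(|\eta|+\eta_n^2/|\eta|\big),
\end{equation}
in which the nonlinear part has a fixed sign.

Let $u$ be a nonconstant solution with $|u|\le1$. Let $\rho$ be the hyperbolic distance in $\R^n_+$, and put
\[
\phi(x)=(1+|x|)^{-2n},\qquad G(x)=\sup_z|\nabla u(z)|\,e^{-4n\rho(x,z)}.
\]
Then $|\nabla u|\le G\le c/y$, $|\nabla\log G|\le4n/y$, and $|\nabla\log\phi|\le2n/y$. By Lemma \ref{basic}(a),
\[
G(x)\le c\int|\nabla u(z)|\,e^{-4n\rho(x,z)}z_n^{-n}\,dz .
\]
We have $\phi(x)x_n^n\le e^{3n\rho(x,z)}\phi(z)z_n^n$, and $e^{-n\rho(\cdot,z)}$ is integrable for the hyperbolic volume. So Fubini's theorem gives
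\begin{equation}\label{Gint}
\int G\phi\le c\int|\nabla u|\phi .
\end{equation}

Assume first that $\nabla u$, and hence $G$, is bounded. Since $|\A^p(\nabla u)|G^{2-p}\le cG$, we may use $y\phi G^{2-p}$ as a test function. The errors from cutting off near $y=0$ and near infinity tend to zero. We obtain
\[
\Big|\int\phi\,G^{2-p}\A^p_n(\nabla u)\Big|\le c\int yG|\nabla\phi|+c|p-2|\int G\phi\le c+c|p-2|\int G\phi .
\]
Since $|s^{p-1}-s|\le c|p-2|$ for $0\le s\le2$, we also have
\[
|G^{2-p}\A^p(\nabla u)-\A^2(\nabla u)|\le c|p-2|G .
\]
Moreover $|\int u_y\phi|\le c$, by integration by parts. Now \eqref{sign} and \eqref{Gint} yield
\[
|b|\int|\nabla u|\phi\le c+c|p-2|\int|\nabla u|\phi .
\]
If $|p-2|$ is small, then $\int|\nabla u|\phi\le c$. Applying this to $u(\cdot+te_n)$ and letting $t\to0$, we remove the assumption on $\nabla u$.

By \eqref{Gint}, $\int_0^1G(x',y)\,dy<\infty$ for almost every $x'$. At such a point $u$ has a vertical limit. The oscillation of $u(\cdot,y)$ on $\{|z'-x'|\le ay\}$ is at most $C\int_y^{2y}G(x',s)\,ds$, which tends to $0$. So the limit is nontangential. \qed

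\subsection{Final Remarks}
Three problems are not settled here. The first is whether Theorem \ref{B} holds, for $p\ne2$, in every domain with uniformly $p$-fat complement; our proof of case (i) uses both exterior balls and Harnack chains. The second is to describe, when $p=2$ and $\{0\}\ne\N\ne\R^n$, all pairs $(\Om,\mu)$ which admit a Fatou theorem. The third is to find the analogue of Theorem \ref{C} for operators which are not odd. Theorem \ref{D} suggests that a one-sided condition should then replace linearity.

\end{document}
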